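\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sq}[1]{\Sigma_{[#1]}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\title{\bf Certificates of non-negativity\\ with linearly many squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Positivstellens\"atze of Krivine--Stengle, Schm\"udgen and Putinar certify the sign of a
polynomial on a semialgebraic subset of $\R^n$ by means of sums of squares. The number of squares
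in a multiplier is the rank of the corresponding matrix in a linear matrix inequality (LMI).
We prove that all three theorems hold with $O(n)$ squares per multiplier, whatever the degrees,
the coefficients and the number of constraints. In Putinar's certificate with a ball constraint,
$11n$ squares suffice for the free term, two for the ball, and one for every other constraint.
On an arbitrary, possibly unbounded, basic closed set, $16n+24$ squares per multiplier suffice in
the Krivine--Stengle certificate, where the classical bounds have order $2^n$. We obtain linear
bounds also for certificates with a fixed denominator, and show that every positive trigonometric
polynomial in $n$ variables is a sum of $4n$ squared moduli. The linear order is optimal in each
case.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Most certificates of non-negativity used in polynomial optimization are identities whose unknowns
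are sums of squares (sos). The Krivine--Stengle Positivstellensatz \cite{Kri,Ste74} provides such an
identity on every basic closed semialgebraic set, at the price of an unknown denominator. On compact
sets, the theorems of Schm\"udgen \cite{Schm} and Putinar \cite{Put} need no denominator. They are
the basis of Lasserre's hierarchy of {\em linear matrix inequality} (LMI) problems \cite{Las}. On
unbounded sets, LMI hierarchies come from the fixed denominators of Reznick \cite{Rez} and of
Putinar and Vasilescu \cite{PV}; see also \cite{MLM}.

In their study of unbounded domains, Pe\~na, Vera and Zuluaga \cite{PVZ} contrast these general
theorems with the $S$-Lemma, whose certificate has a size that is known in advance. They obtain
certificates of known degree by using non-negative polynomials on a larger set in place of sos
polynomials. For an sos certificate, size has two components: the degree of the squares, and their
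number. In the theorems of Schm\"udgen and Putinar the degree cannot be bounded in terms of the
degree of the data, even in one variable \cite{Ste96}. This article is about the number of squares.
In the $S$-Lemma it is at most $n+1$, where $n$ is the number of variables. We show that a bound of
the same order holds in general.

The published bounds are much larger. Pfister \cite{Pfi} proved that a polynomial that is
non-negative on $\R^n$ is a sum of $2^n$ squares of rational functions. By work of Cassels, Ellison
and Pfister \cite{Cas,CEP}, $n+2$ squares can be necessary when $n\ge2$; see \cite{Ben,BW} for
recent discussions of this gap. Mah\'e \cite{Mah} extended Pfister's method to rings, which yields
Krivine--Stengle certificates with a number of squares of order $2^n$. Without denominators,
Choi, Dai, Lam and Reznick \cite{CDLR} showed that sos polynomials in two variables can need
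arbitrarily many squares. For the certificates of Schm\"udgen and Putinar, the rank bounds of
Barvinok \cite{Bar} and Pataki \cite{Pat} grow with the degree of the certificate. Likewise, the
number of squares in Dritschel's multivariate Fej\'er--Riesz theorem \cite{Dri} depends on the
polynomial.

Our main result is that the three Positivstellens\"atze hold with $O(n)$ squares in each multiplier
(Theorem~\ref{thm:main}). The Krivine--Stengle part needs no compactness and no condition at
infinity. The Schm\"udgen and Putinar parts are polynomial identities with no denominators. From
the latter we derive certificates with a fixed denominator and $O(n)$ squares on unbounded domains
(Theorem~\ref{thm:unbounded}). In all of them, $n$ squares can be necessary
(Proposition~\ref{prop:lower}).

The proofs are elementary and rest on two devices. The first eliminates one variable from a positive
polynomial at the cost of a bounded number of {\em additional} squares, but it introduces a
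denominator. It combines the resolvent in Euler's proof of the fundamental theorem of algebra, a
norm computation in the spirit of Knebusch's norm principle \cite{Lam}, and a linear-algebra form of
Cassels' descent \cite{Cas}. The second device removes a denominator, again at a bounded additional
cost. It uses products of reflections that imitate the Eichler transformations of strong
approximation theory.

Section~\ref{sec:main} states the main result and reduces it to two special cases,
Theorems~\ref{thm:algebra} and~\ref{thm:ball}. Section~\ref{sec:unbounded} treats fixed denominators
and LMI hierarchies. The longer proofs are postponed: Section~\ref{sec:elim} contains the
elimination step, and Sections~\ref{sec:proofalg} and~\ref{sec:proofball} prove the two special
cases. Section~\ref{sec:lower} gives the lower bound, and Section~\ref{sec:remarks} lists what
remains open.

\section{Short certificates of non-negativity}
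\label{sec:main}

Throughout, $n\ge1$, $\R[x]=\R[x_1,\dots,x_n]$, and $\Ball=\{x\in\R^n:\|x\|\le1\}$. All algebras are
commutative.

\begin{definition}[Sums of $k$ squares]
For an $\R$-algebra $A$, let $\Sq{k}(A)=\{a_1^2+\dots+a_k^2: a_1,\dots,a_k\in A\}$. We omit $A$ when
it is clear from the context.
\end{definition}

For $h=h_1+ih_2\in A[i]:=A\otimes_\R\C$ we put $\bar h=h_1-ih_2$ and $|h|^2=h\bar h=h_1^2+h_2^2$.
Thus conjugation acts only on the coefficients of a polynomial. The two- and four-square identities
give
\begin{equation}
\label{eq:euler}
\Sq{2}\cdot\Sq{2k}\subseteq\Sq{2k},\qquad \Sq{4}\cdot\Sq{4k}\subseteq\Sq{4k}.
\end{equation}

Given $g_1,\dots,g_m\in\R[x]$, let
\[
S=\{x\in\R^n: g_j(x)\ge0,\ j=1,\dots,m\}.
\]

\begin{definition}[Short elements of the pre-order]
Write $g_J=\prod_{j\in J}g_j$ for $J\subseteq\{1,\dots,m\}$, and let
$T_k(g)=\{\sum_J\sigma_Jg_J:\sigma_J\in\Sq{k}(\R[x])\text{ for all }J\}$.
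\end{definition}

\begin{theorem}
\label{thm:main}
Let $f,g_1,\dots,g_m\in\R[x]$.
\begin{enumerate}[(i)]
\item\label{it:ks} If $f\ge0$ on $S$, then $fp=f^{2e}+q$ for some $e\in\N$ and
$p,q\in T_{16n+24}(g)$. If $f>0$ on $S$, then $fp=1+q$ for some $p,q\in T_{16n+24}(g)$.
\item\label{it:put} If $f>0$ on $S\cap\Ball$, then
\[
f=\sigma_0+\sigma_1(1-\|x\|^2)+\sum_{j=1}^m r_j^2g_j
\]
for some $\sigma_0\in\Sq{11n}(\R[x])$, $\sigma_1\in\Sq{2}(\R[x])$ and $r_1,\dots,r_m\in\R[x]$.
\item\label{it:schm} If $S$ is compact and $f>0$ on $S$, then $f\in T_{43n+51}(g)$.
\end{enumerate}
\end{theorem}

Equality constraints $h_1=\dots=h_s=0$ are covered by the single inequality $-\sum_kh_k^2\ge0$. For
instance, by \eqref{it:schm}, a polynomial that is positive on a compact real algebraic set in $\R^n$
is a sum of $43n+51$ squares modulo the defining equations.

Theorem~\ref{thm:main} follows from two results that involve no constraints $g_j$. By the {\em real
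locus} of $B=\R[y_1,\dots,y_N]/I$ we mean the zero set of $I$ in $\R^N$.

\begin{theorem}
\label{thm:algebra}
Let $B$ be a finitely generated $\R$-algebra of Krull dimension at most $n$ whose real locus is
compact, possibly empty. If $f\in B$ is positive on the real locus, then
\[
\delta^2f\in1+\Sq{16n+24}(B)\quad\text{for some }\delta\in B.
\]
In particular (taking $f=0$), if the real locus is empty, then $-1\in\Sq{16n+24}(B)$.
\end{theorem}

Let $\T_n$ be the algebra of real trigonometric polynomials in $\theta_1,\dots,\theta_n$. It is an
integral domain.

\begin{theorem}
\label{thm:ball}
\begin{enumerate}[(i)]
\item\label{it:torus} Every everywhere positive $f\in\T_n$ lies in $\Sq{8n}(\T_n)$. That is,
$f=|h_1|^2+\dots+|h_{4n}|^2$ for some complex trigonometric polynomials $h_k$.
\item\label{it:ball} Every $f\in\R[x]$ that is positive on $\Ball$ lies in
$\Sq{11n}(\R[x])+(1-\|x\|^2)\Sq{2}(\R[x])$.
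\end{enumerate}
\end{theorem}

We also use a standard device for absorbing constraints (cf.\ \cite{Schw}).

\begin{lemma}
\label{lem:absorb}
Let $X$ be compact, let $A$ be a dense subalgebra of $C(X,\R)$, and let $f,g_1,\dots,g_m\in A$. If
$f>0$ wherever all $g_j\ge0$, then $f-\sum_jr_j^2g_j>0$ on $X$ for some $r_j\in A$.
\end{lemma}

\begin{proof}
Let $\varphi_j=\max(-g_j,0)$. The function $\sum_j\varphi_j^3$ is positive on the compact set
$\{f\le0\}$. Hence $f-\sum_j(K\varphi_j)^2g_j=f+K^2\sum_j\varphi_j^3>0$ on $X$ for large $K$. Take
$r_j$ uniformly close to $K\varphi_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part \eqref{it:put} follows from Lemma~\ref{lem:absorb} with $X=\Ball$ and
Theorem~\ref{thm:ball}\eqref{it:ball}.

For the other parts we adjoin square roots. The algebra $A=\R[x][y_1,\dots,y_m]/(y_j^2-g_j)$ is free
over $\R[x]$ with basis $y_J=\prod_{j\in J}y_j$, so it has dimension $n$. Let $\av:A\to\R[x]$ be the
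average over all sign changes of the $y_j$. It is $\R[x]$-linear and
\begin{equation}
\label{eq:av}
\av\Big(\big(\textstyle\sum_Jh_Jy_J\big)^2\Big)=\sum_Jh_J^2g_J,\qquad\text{so}\qquad
\av\big(\Sq{k}(A)\big)\subseteq T_k(g).
\end{equation}
Put $M=16n+24$.

\eqref{it:ks} If $f>0$ on $S$, let $R=\R[x]$. Otherwise we may assume $f\ne0$, and we let
$R=\R[x][1/f]$. Adjoin to $R$ square roots of $-f,g_1,\dots,g_m$. The resulting algebra has dimension
$n$ and empty real locus, so in it $-1$ is a sum of $M$ squares by Theorem~\ref{thm:algebra}.
Averaging as in \eqref{eq:av} gives $-1=q-fp$, where $p$ and $q$ have the form $\sum_J\sigma_Jg_J$
with $\sigma_J\in\Sq{M}(R)$. If $R\neq\R[x]$, multiply by a large even power of $f$.

\eqref{it:schm} After scaling the variables, $\omega:=1-\|x\|^2$ is positive on $S$. The real locus
$X$ of $A$ is compact, so Theorem~\ref{thm:algebra} gives $\delta_1\in A$ with
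$\delta_1^2\omega\in1+\Sq{M}(A)$. In particular $\delta_1$ has no zero on $X$. Let $\delta\in\R[x]$ be
the product of the images of $\delta_1$ under all sign changes. Then $\delta$ has no zero on $X$, and
$\delta^2\omega\in\Sq{M+1}(A)$.

The algebra $A/(\delta^2)$ has empty real locus, so in it $-1$ is a sum of $M$ squares. Since
$4f=(f+1)^2-(f-1)^2$, we can write
\[
f=w_1^2+\dots+w_{M+1}^2+\delta^2f_1,\qquad w_k,f_1\in A.
\]
We may change each $w_k$ by a multiple of $\delta^2$, adjusting $f_1$. Approximating $w_k/\delta^2$ on
$X$ by elements of $A$, we make the $w_k$ so small that $f_1>0$ on $X$. Then $\av(f_1)>0$ on $S$, and
\eqref{it:put} gives $\av(f_1)=\sigma_0+\sigma_1\omega+\sum_jr_j^2g_j$. Therefore
\[
f=\av\Big(\sum_kw_k^2\Big)+\av(\sigma_1\delta^2\omega)+\delta^2\Big(\sigma_0+\sum_jr_j^2g_j\Big).
\]
By \eqref{eq:euler} and \eqref{eq:av}, the three terms lie in $T_{M+1}(g)$, $T_{M+2}(g)$ and
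$T_{11n}(g)$. Finally, $2M+3+11n=43n+51$.
\end{proof}

\section{Fixed denominators on unbounded domains}
\label{sec:unbounded}

In Theorem~\ref{thm:main}\eqref{it:ks} the multiplier of $f$ is unknown, so the search for the best
lower bound on $f$ is not an LMI problem. Here we fix the multiplier to be a power of
$\rho:=1+\|x\|^2$. As in \cite{PVZ}, $\tilde p$ denotes the homogeneous component of highest degree
of a polynomial $p$.

\begin{theorem}
\label{thm:unbounded}
Let $f,g_1,\dots,g_m\in\R[x]$, where $S$ may be unbounded.
\begin{enumerate}[(i)]
\item\label{it:eps} Let $d\ge\max(1,\deg f)$. Then $f\ge0$ on $S$ if and only if for every
$\epsilon>0$ there are $e\in\N$, $\sigma\in\Sq{11n+11}(\R[x])$ and $r_j\in\R[x]$ with
\[
\rho^e(f+\epsilon\rho^d)=\sigma+\sum_{j=1}^mr_j^2g_j.
\]
\item\label{it:exact} Assume that $f,g_1,\dots,g_m$ have even degrees, that $f>0$ on $S$, and that
$\tilde f>0$ on $\{x\ne0:\tilde g_j(x)\ge0,\ j=1,\dots,m\}$. Then there are $e\in\N$,
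$\sigma,\sigma'\in\Sq{11n+11}(\R[x])$ and $r_j,s_j\in\R[x]$ with
\[
\rho^ef=\sigma+\rho\sigma'+\sum_{j=1}^m(r_j^2+\rho s_j^2)g_j.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
In both parts we apply Theorem~\ref{thm:main}\eqref{it:put} in $n+1$ variables
$y=(y_0,\dots,y_n)$, with $\|y\|^2-1\ge0$ among the constraints. We then restrict the identity to
the unit sphere, where this constraint and the ball constraint vanish.

\eqref{it:eps} Sufficiency follows by letting $\epsilon\to0$. For necessity, the map
$y(x)=(2-\rho,2x)/\rho$ is a bijection from $\R^n$ onto the unit sphere minus the point
$(-1,0,\dots,0)$. Let $\deg p\le k$ with $k\ge1$. Let $\hat p(y)$ be the degree $k$ homogenization of
$p$, evaluated at $\frac12(1+y_0,y_1,\dots,y_n)$. Then $\hat p(y(x))=p(x)/\rho^k$, and $\hat p$
vanishes at the missing point. Take $k=d$ for $f$ and an even $k$ for each $g_j$. Then
$\hat f+\epsilon>0$ at all points of the sphere where all $\hat g_j\ge0$. Substitute $y=y(x)$ in the
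resulting certificate and multiply by a large even power of $\rho$.

\eqref{it:exact} Let $F$ and $G_j$ be the homogenizations of $f$ and $g_j$. They are even functions,
and $F>0$ at all points of the sphere where all $G_j\ge0$. Evaluate the resulting certificate at the
two points $\pm(1,x)/\sqrt\rho$ and average. A polynomial takes the values
$(r\pm s\sqrt\rho)/\rho^k$ at these points, with $r,s\in\R[x]$, so its square averages to
$(r^2+\rho s^2)/\rho^{2k}$. Now multiply by a large power of $\rho$. This preserves the shape of the
terms, since $\rho(r^2+\rho s^2)=(\rho s)^2+\rho r^2$.
\end{proof}

Without the bounds on the number of squares, these certificates are due to \cite{Rez,PV,MLM}.

\subsection{Low rank in LMI hierarchies}

An sos polynomial is a sum of $k$ squares exactly when it has a positive semidefinite Gram matrix of
rank at most $k$. Apply Theorem~\ref{thm:main}\eqref{it:put} to $f-\lambda$, for $\lambda$ below the
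minimum of $f$ on $S\cap\Ball$. It follows that Lasserre's hierarchy still converges to the minimum
if its Gram matrices are required to have ranks at most $11n,2,1,\dots,1$. In the same way, the LMI
problems that search for the certificates in Theorem~\ref{thm:unbounded} have solutions of rank
$O(n)$ at all sufficiently high levels. These rank bounds do not depend on the level, although the
size of the matrices does.

\section{Elimination of one variable}
\label{sec:elim}

The following proposition is used in the proofs of both Theorem~\ref{thm:algebra} and
Theorem~\ref{thm:ball}. It reduces the positivity of a polynomial in $u$ to that of a {\em single}
polynomial in its coefficients.

\begin{proposition}
\label{prop:elim}
Let $d\ge1$ and $F_c(u)=c_0u^{2d}+c_1u^{2d-1}+\dots+c_{2d}$. Let $C\subseteq\R^{2d+1}$ be a non-empty
compact set such that $c_0>0$ and $F_c>0$ on $\R$ for all $c\in C$. Then there are $T\in\R[c]$,
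positive on $C$, and $r,g\in\C[c,u]$, of degree at most $d$ in $u$, such that
\[
T^2F_c=|r|^2+T|g|^2\qquad\text{in }\R[c,u].
\]
\end{proposition}

We first solve the corresponding congruence.

\begin{lemma}
\label{lem:norm}
Let $P_c(u)=u^{2d}+c_1u^{2d-1}+\dots+c_{2d}$, and let $C\subseteq\R^{2d}$ be a compact set such that
$P_c$ has no real root for $c\in C$. Then there are $a\in\R[c]$, positive on $C$, and $h\in\C[c,u]$
such that $P_c$ divides $|h|^2+a$ in $\R[c,u]$.
\end{lemma}

\begin{proof}
Take indeterminates $z_1,\dots,z_{2d}$, and identify $\R[c]$ with the symmetric polynomials in $\R[z]$
by $P_c(u)=\prod_j(u-z_j)$. For each subset $I\subseteq\{1,\dots,2d\}$ with $d$ elements, put
\[
\eta_I=-i\Big(\sum_{j\in I}z_j-\sum_{j\notin I}z_j\Big)\in\C[z],
\qquad\text{and let}\qquad D(c,\ell)=\prod_I(\ell-\eta_I).
\]
The product is symmetric in $z$. Conjugation of coefficients sends $\eta_I$ to $\eta_{I^c}$, where
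$I^c$ is the complement of $I$. Hence $D\in\R[c,\ell]$.

Now let $c\in C$, and let the $z_j$ be the roots of $P_c$. By compactness there is $\beta>0$,
independent of $c$, with $|\im z_j|\ge\beta$ for all $j$. The function $\gamma(c)=\sum_j|\im z_j|$ is
continuous on $C$. Let $I_+=\{j:\im z_j>0\}$. The roots come in conjugate pairs, so $I_+$ has $d$
elements and $\eta_{I_+}=\gamma(c)$. Any other $I$ contains an index outside $I_+$ and misses one in
$I_+$, so
\[
\re\eta_I=\sum_{j\in I}\im z_j-\sum_{j\notin I}\im z_j\le\gamma(c)-4\beta.
\]
By the Weierstrass theorem there is $\lambda\in\R[c]$ with $\gamma-4\beta<\lambda<\gamma$ on $C$. The
only root of the monic real polynomial $D(c,\cdot)$ in $[\lambda(c),\infty)$ is then the simple root
$\gamma(c)$. Therefore $a:=-D(c,\lambda(c))$ is positive on $C$.

Return to indeterminates. The polynomial $H=\prod_{I\ni1}(\lambda-\eta_I)$ is symmetric in
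$z_2,\dots,z_{2d}$, so $H=h(c,z_1)$ for some $h\in\C[c,u]$. Since
$\bar H=\prod_{I\not\ni1}(\lambda-\eta_I)$, we have $H\bar H=-a$. Thus $|h|^2+a$ vanishes at $u=z_1$,
and by symmetry at every $u=z_j$. Its remainder modulo $P_c$ has degree less than $2d$ and has $2d$
distinct roots, so it is zero.
\end{proof}

\begin{example}
For $P=u^2+c$ the construction gives $h=\lambda+2iu$ and $a=4c-\lambda^2$, and indeed
$|h|^2+a=4P$. Here $a$ is positive precisely when $\lambda$ separates the two roots
$\pm2\sqrt c$ of $D$.
\end{example}

\begin{proof}[Proof of Proposition~\ref{prop:elim}]
Let $R$ be the ring of fractions of $\R[c]$ whose denominators have no zero on $C$. The polynomials
$F_1=F_c/c_0$ and $F_2=u^2+c_0$ in $R[u]$ are monic, and have no real root at any point of $C$. Apply
Lemma~\ref{lem:norm} to the compact set of coefficient vectors of $F_1F_2$, and substitute. We obtain
$a\in R$, positive on $C$, and $h\in R[i][u]$ such that both $F_1$ and $F_2$ divide $|h|^2+a$.

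Let $F$ be either of them, of degree $2k$. If $r\equiv hg \pmod F$, then also
$\bar r\equiv\bar h\bar g\pmod F$, and so
\begin{equation}
\label{eq:div}
|r|^2+a|g|^2\equiv0\pmod F.
\end{equation}
Consider the map $(r,g)\mapsto r-hg\bmod F$ on pairs of polynomials of degree less than $k$. It is
given by a $2k\times2k$ matrix over $R[i]$. At each point of $C$ this matrix is injective. Indeed,
for a pair in the kernel, $|r|^2+a|g|^2$ is divisible by $F$ and has degree less than $2k$. So it is
zero, and $a>0$ forces $r=g=0$. The determinant therefore has no zero on $C$. Its squared modulus is
a unit of $R$, and the matrix is invertible over $R[i]$.

Taking the preimage of $-u^k$, we find a monic $r$ of degree $k$ and a $g$ of degree less than $k$
with $r\equiv hg\pmod F$. Then $|r|^2+a|g|^2$ is monic of degree $2k$, and by \eqref{eq:div} it equals
$F$. We apply this to $F_1$ and to $F_2$, and set $u=0$ in the second identity:
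\[
F_c/c_0=|r_1|^2+a|g_1|^2,\qquad c_0=|r_2|^2+a|g_2|^2,\qquad r_2,g_2\in R[i].
\]
Multiplying gives $F_c=|r_3|^2+a|g_3|^2$, where $r_3=r_1r_2-ag_1\bar g_2$ and
$g_3=r_1g_2+g_1\bar r_2$ have degree at most $d$ in $u$. Let $\delta\in\R[c]$ be a common denominator
of $a,r_3,g_3$ with no zero on $C$. Then $T=a\delta^4$, $r=Tr_3$ and $g=a\delta^2g_3$ are polynomials
with the required properties.
\end{proof}

\section{Proof of Theorem~\ref{thm:algebra}}
\label{sec:proofalg}

To iterate Proposition~\ref{prop:elim}, the coefficients must range over a compact set at every
step. We arrange this with weights. Give the variable $x_j$ the weight $2^j$, for $j=0,1,2,\dots$.
Let $\D_j$ be the set of weighted homogeneous polynomials in $\R[x_0,\dots,x_j]$ that are positive on
$\R^{j+1}\setminus\{0\}$ and whose weight is a positive multiple of $2^{j+1}$. Positivity can be
tested on the unit sphere. So if $F\in\D_j$ has weight $w$, then $F-\epsilon x_0^w\in\D_j$ for small
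$\epsilon>0$.

\begin{lemma}
\label{lem:chain}
For every $F\in\D_j$ there is $\delta\in\R[x_1,\dots,x_j]$ with
\[
\delta^2F(1,x_1,\dots,x_j)\in1+\Sq{8j}(\R[x_1,\dots,x_j]).
\]
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$, $F(1)$ is a positive constant. Let $j\ge1$, let $F$ have weight
$w=2d\cdot2^j$, and choose $\epsilon>0$ with $G:=F-\epsilon x_0^w\in\D_j$. Write
$x'=(x_0,\dots,x_{j-1})$. The polynomial $\Delta=\sum_{k<j}x_k^{2^{j-k}}$ has weight $2^j$ and is
positive for $x'\ne0$. Write
\[
G(x',\Delta u)/\Delta^{2d}=\sum_{k=0}^{2d}c_k(x')u^{2d-k}.
\]
Each $c_k\in\R[x'][1/\Delta]$ has weight zero, and $c_0=G(0,1)>0$. For $x'\ne0$ this polynomial in $u$
is positive on $\R$. Its coefficient vector ranges over a compact set, namely the image of
$\{\Delta=1\}$.

Apply Proposition~\ref{prop:elim}, substitute $c=c(x')$ and $u=x_j/\Delta$, and multiply by
$\Delta^{4e+2d}$ with $e$ large. With $t=\Delta^{2e}T(c(x'))$ we get
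\[
t^2G=|r|^2+t|g|^2,\qquad t\in\D_{j-1},\quad r,g\in\C[x_0,\dots,x_j].
\]
Let $w'$ be the weight of $t$, and choose $\eta>0$ with $b:=t-\eta x_0^{w'}\in\D_{j-1}$. From now on
set $x_0=1$. Then $t=b+\eta$ and $t^2=(b-\eta)^2+4\eta b$, so
\[
t^2F=\epsilon(b-\eta)^2+|r|^2+\eta|g|^2+b\,(4\epsilon\eta+|g|^2).
\]
With $t_1=t/\sqrt{4\epsilon\eta}$, this says that $t_1^2F\in\Sq{5}+b(1+\gamma)$ for some
$\gamma\in\Sq{2}$. By induction, $\delta_1^2b=1+\sigma$ for some $\delta_1$ and some
$\sigma\in\Sq{8j-8}$. Hence
\[
(\delta_1t_1)^2F\in1+\Sq{5}+\gamma+(1+\gamma)\sigma.
\]
Since $1+\gamma\in\Sq{4}$, the last term lies in $\Sq{8j-8}$ by \eqref{eq:euler}.
\end{proof}

It remains to express $f$ as a value of some $F\in\D_l$ with $l=2n+3$. For this we use Schm\"udgen's
theorem \cite{Schm} in its qualitative form: in a finitely generated $\R$-algebra with compact real
locus, every element that is positive on the real locus is a sum of squares. (When the locus is
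empty, this follows from the real Nullstellensatz.) For the dimension of semialgebraic sets, see
\cite{BCR}.

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
We may assume $B\ne0$. Take generators of $B$, the first of which is $f$. Multiply them by a small
positive constant, so that the sum of their squares is less than $1$ on the real locus. By
Schm\"udgen's theorem we can extend them to generators $b=(b_1,\dots,b_N)$ with $\sum_kb_k^2=1$. Since
$b_1$ is a positive multiple of $f$, we may assume $f=b_1$.

Let $V\subseteq\C^N$ be the set of complex points of $B$, embedded by $b$. Let $Z\subseteq\C^{N+1}$ be
the cone over its projective closure, with coordinates $z_0,\dots,z_N$. Then
$Z\cap\{z_0=1\}=\{1\}\times V$, the complex dimension of $Z$ is at most $n+1$, and
$z_0^2=z_1^2+\dots+z_N^2$ on $Z$.

Let $Z'$ be the set of $z\in Z$ of norm one whose real and imaginary parts are linearly independent.
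It is semialgebraic, of real dimension at most $2n+1$. For $z\in Z'$, evaluation at $z$ maps the space
of real linear forms onto $\C$. Hence the real linear forms $\ell$ with $\ell(z)^{2^j}\in\R$ form a
finite union of hyperplanes in $\R^{N+1}$. With $l=2n+3$, the semialgebraic set
\[
\{(z,\ell_2,\dots,\ell_l): z\in Z',\ \ell_j(z)^{2^j}\in\R\text{ for }j=2,\dots,l\}
\]
thus has dimension at most $2n+1+(2n+2)N<(2n+2)(N+1)$. Fix a tuple $(\ell_2,\dots,\ell_l)$ outside its
projection, and define
\[
\pi:Z\to\C^{l+1},\qquad
\pi(z)=\big(z_0,\ z_0z_1,\ \ell_2(z)^{4},\ \dots,\ \ell_l(z)^{2^l}\big).
\]
Its coordinate $x_j$ is homogeneous of degree $2^j$ in $z$. We claim that
\begin{equation}
\label{eq:real}
z\in Z\setminus\{0\}\text{ and }x=\pi(z)\in\R^{l+1}\quad\Longrightarrow\quad x_0\ne0\text{ and }x_1>0.
\end{equation}
Indeed, $z/\|z\|\notin Z'$ by the choice of the $\ell_j$. So $z=\lambda v$ with $\lambda\in\C$ and
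$v\in Z$ real. The equation $v_0^2=v_1^2+\dots+v_N^2$ gives $v_0\ne0$, and we may take $v_0=1$. Then
$(v_1,\dots,v_N)$ is in the real locus, so $v_1>0$. Now $x_0=\lambda$ is real and non-zero, and
$x_1=\lambda^2v_1>0$.

By \eqref{eq:real}, $\pi$ vanishes only at the origin, and by homogeneity it is proper. Thus
$Y=\pi(Z)$ is closed. It is also constructible, so it is an algebraic set. It contains the origin and
is invariant under weighted scaling. Hence it is the zero set of weighted homogeneous polynomials
$P_1,\dots,P_s\in\C[x_0,\dots,x_l]$ of positive weight.

Let $\xi=\pi(1,b)=(1,f,\dots)\in B^{l+1}$. Each $P_k(\xi)\in B[i]$ vanishes on $V$, so it is nilpotent.
Replacing the $P_k$ by suitable powers, we may assume that $P_k(\xi)=0$ and that all $P_k$ have the same
weight $w/2$, a multiple of $2^l$. By \eqref{eq:real}, $x_0^{w-2}x_1$ is positive at every real zero of
$\sum_k|P_k|^2$ other than the origin. By compactness of the unit sphere,
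\[
F=x_0^{w-2}x_1+K\sum_k|P_k|^2
\]
lies in $\D_l$ for large $K$. Moreover $F(\xi)=f$. Substituting $\xi$ in Lemma~\ref{lem:chain} gives
$\delta^2f\in1+\Sq{8l}(B)$, and $8l=16n+24$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ball}}
\label{sec:proofball}

We now have to remove denominators. Let $A$ be an $\R$-algebra that is an integral domain. Let
$\Lambda$ be a free $A$-module with a symmetric bilinear form $\langle\cdot,\cdot\rangle$, and put
$q(w)=\langle w,w\rangle$. A {\em unit vector} is a $\nu\in\Lambda$ with $q(\nu)=1$. The reflection
$w\mapsto w-2\langle w,\nu\rangle\nu$ in a unit vector is an isometry of $\Lambda$.

\begin{lemma}
\label{lem:remove}
Let $s\in A\setminus\{0\}$ and $a\in sA$. Assume that $\Lambda$ is generated as an abelian group by
unit vectors $\nu$ with the following property:
\begin{equation}
\label{eq:tilt}
\text{there is }\nu'\in\nu+s\Lambda\text{ with }q(\nu')=1-a.
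\end{equation}
Let $p\in A$ satisfy $sp\in q(\Lambda)$. Then for all real $\epsilon,\kappa>0$ there are $w\in\Lambda$
and $\mu\in A$ with
\begin{equation}
\label{eq:removed}
p+\epsilon^2=s\,q(w)+(\epsilon+\kappa\mu)^2+(sa-\kappa^2)\mu^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $c=\epsilon\kappa$, and define $Q(w,\mu)=q(w)+2c\mu+a\mu^2$ on $\Lambda\times A$. For $\nu$ and
$\nu'$ as in \eqref{eq:tilt} and $\lambda\in A$,
\[
Q(w+\lambda\nu',\mu+\lambda)=Q(w,\mu)+2\lambda\big(\langle w,\nu'\rangle+c+a\mu\big)+\lambda^2.
\]
So $Q$ is unchanged when $\lambda=-2(\langle w,\nu'\rangle+c+a\mu)$. Modulo $s\Lambda$, this move
replaces $w$ by $w-2\langle w,\nu\rangle\nu-2c\nu$. Next reflect the first component in $\nu$, which
also preserves $Q$. The two moves together replace $w$ by $w+2c\nu$ modulo $s\Lambda$. The same holds
with $-\nu$ in place of $\nu$.

Let $q(v)=sp$, and write $-v/(2c)$ as a finite sum of such vectors $\pm\nu$. Starting from $(v,0)$ and
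making the corresponding moves, we reach a pair $(sw,\mu_1)$ with
\[
s^2q(w)+2c\mu_1+a\mu_1^2=sp.
\]
Since $a\in sA$ and $2c$ is invertible, $\mu_1=s\mu$ for some $\mu\in A$. Dividing by $s$ gives
$p=s\,q(w)+2c\mu+sa\mu^2$, which is \eqref{eq:removed}.
\end{proof}

We recall the Fej\'er--Riesz theorem \cite[Section 1.2]{Sze}: a non-negative $f\in\T_1$ equals
$|H(e^{i\theta})|^2$ for a polynomial $H$, which can be taken real if $f$ is even. For real $H$ we
have $H(e^{i\theta})=P(\cos\theta)+i\sin\theta\,Q(\cos\theta)$ with real polynomials $P,Q$. Hence
\begin{equation}
\label{eq:lukacs}
\text{every $p\in\R[\tau]$ that is non-negative on $[-1,1]$ has the form } P^2+(1-\tau^2)Q^2.
\end{equation}

\subsection{The torus}

We use the substitution $u=\tan(\theta/2)$. With $z=e^{i\theta}$ it gives
\begin{equation}
\label{eq:cayley}
z=\frac{1+iu}{1-iu},\qquad\frac1{1-iu}=\frac{z+1}2,\qquad\frac u{1-iu}=\frac{z-1}{2i}.
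\end{equation}

\begin{proposition}
\label{prop:step}
Let $n\ge2$, and let $f\in\T_n$ be everywhere positive. Then $f\in\Sq{6}(\T_n)+b\,\Sq{3}(\T_n)$ for
some everywhere positive $b\in\T_{n-1}$.
\end{proposition}

\begin{proof}
Choose $\epsilon>0$ with $p:=f-\epsilon^2>0$, and put $u=\tan(\theta_n/2)$. For some $d\ge1$ we have
$p=F(u)/(1+u^2)^d$, where $F\in\T_{n-1}[u]$ has degree at most $2d$. The coefficient of $u^{2d}$ is the
value of $p$ at $\theta_n=\pi$, so it is positive. The coefficient vector of $F$ ranges over a compact
set. Apply Proposition~\ref{prop:elim} and divide by $|(1-iu)^d|^2$. By \eqref{eq:cayley}, we get
\[
t^2p=|r|^2+t|g|^2,\qquad t\in\T_{n-1},\quad t>0,\quad r,g\in\T_n[i].
\]
After rescaling $t$, $r$ and $g$, we may assume $\alpha<t<1$ for a constant $\alpha>0$. Put
$\tau=(2t-1-\alpha)/(1-\alpha)$ and $b=1-\tau^2$. Then $b\in\T_{n-1}$ is everywhere positive. By
\eqref{eq:lukacs}, any polynomial in $t$ that is non-negative on $[\alpha,1]$ lies in
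$\Sq{1}+b\,\Sq{1}$. In particular $t=P^2+bQ^2$ with $P,Q\in\R[t]$.

Let $A=\T_n$ and $\Lambda=A[i]^3$, with
\[
q(w)=|w_1|^2+|w_2|^2+b|w_3|^2.
\]
Let $s=t^2$ and $a=2s-s^2$. Then $sp=q(r,Pg,Qg)$. Every complex number is a finite sum of numbers of
modulus one. So $\Lambda$ is generated as a group by the unit vectors
\[
(\zeta,0,0),\quad(0,\zeta,0),\quad(\zeta\tau,0,\zeta),\qquad
\zeta=e^{i(\varphi+k\cdot\theta)},\ \varphi\in\R,\ k\in\Z^n.
\]
Condition \eqref{eq:tilt} holds with $\nu'=(1-s)\nu$. Apply Lemma~\ref{lem:remove} with
$\kappa=\alpha^2$. In \eqref{eq:removed}, the term $s\,q(w)=q(tw)$ lies in $\Sq{4}+b\,\Sq{2}$. The
factor $sa-\kappa^2=t^4(2-t^2)-\alpha^4$ is non-negative for $t\in[\alpha,1]$, so it lies in
$\Sq{1}+b\,\Sq{1}$. Adding the three terms proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}\eqref{it:torus}]
We show by induction on $j=1,\dots,n$ that
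\[
f\cdot\Sq{4}(\T_n)\subseteq\Sq{8j}(\T_n)\qquad\text{for every everywhere positive }f\in\T_j.
\]
For $j=1$ this follows from the Fej\'er--Riesz theorem and \eqref{eq:euler}. For $j\ge2$,
Proposition~\ref{prop:step} and \eqref{eq:euler} give $f\,\Sq{4}\subseteq\Sq{8}+b\,\Sq{4}$, with
$b\in\T_{j-1}$ everywhere positive. By induction $b\,\Sq{4}\subseteq\Sq{8j-8}$.
\end{proof}

\subsection{The ball}

Let $\omega=1-\|x\|^2$. For $0\le j\le n$, let $t_j=\prod_{k\le j}(1+x_k^2)$ and $A_j=\R[x][1/t_j]$, so
that $A_0=\R[x]$. The substitution $x_k=\tan(\theta_k/2)$ makes $\T_n$ a subalgebra of $A_n$. It
contains $p/t_n^e$ whenever $p\in\R[x]$ has degree at most $2e$ in each variable. We first find a
certificate over $A_n$, and then remove the denominators $1+x_j^2$ one at a time.

\begin{lemma}
\label{lem:start}
If $p\in\R[x]$ is positive on $\Ball$, then $p\in\Sq{9n}(A_n)+\omega\,\Sq{2}(A_n)$.
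\end{lemma}

\begin{proof}
Let $\chi_k=x_k^{2n-1}/(1+x_k^2)^n$ and $\psi=\sum_k\chi_kx_k$, and put
\[
\gamma:=\sum_k\chi_k^2-\psi^2=\sum_k(\chi_k-\psi x_k)^2+\omega\psi^2\ \in\ \Sq{n}(A_n)+\omega\,\Sq{1}(A_n).
\]
In terms of $v_k=x_k^2/(1+x_k^2)=\sin^2(\theta_k/2)$ we have
\[
\gamma=\sum_kv_k^{2n-1}(1-v_k)-\Big(\sum_kv_k^n\Big)^2\in\T_n.
\]
Since $v^{2n-1}(1-v)\le1/(2n)$ on $[0,1]$, we get $\gamma\le-1/2$ wherever some $\theta_k=\pi$.

Take $e$ so large that $p/t_n^{2e}$ and $\omega/t_n^{2e}$ lie in $\T_n$. A point of the torus where
$\gamma\ge0$ and $\omega/t_n^{2e}\ge0$ corresponds to a point of $\Ball$, so $p/t_n^{2e}>0$ there. By
Lemma~\ref{lem:absorb} and Theorem~\ref{thm:ball}\eqref{it:torus},
\[
p/t_n^{2e}=\sigma+r_1^2\gamma+r_2^2\omega/t_n^{2e},\qquad\sigma\in\Sq{8n}(\T_n),\quad r_1,r_2\in\T_n.
\]
Multiply by $t_n^{2e}$.
\end{proof}

\begin{lemma}
\label{lem:units}
Let $A=A_j$ with $0\le j\le n$, and let $k\ge n+2$. Then the module $\Lambda(k)=A^{k+1}$, with
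$q(w)=w_1^2+\dots+w_k^2+\omega w_{k+1}^2$, is generated as an abelian group by its unit vectors.
\end{lemma}

\begin{proof}
Let $U$ be the subgroup generated by the unit vectors. It is stable under all isometries, among them
the permutations and sign changes of the first $k$ coordinates. Let $e_1,\dots,e_{k+1}$ be the standard
basis, and let $E=\{a\in A:ae_1\in U\}$. This is a subgroup containing $1$. Rotating $ae_1$ by the
angles $\pm\varphi$ in the plane of $e_1,e_2$ and adding shows that $2\cos\varphi\cdot E\subseteq E$. So
$E$ is a real vector space. Subtracting from $w\in U$ its image under a sign change, and permuting,
shows that $w_1,\dots,w_k\in E$.

If $\nu$ is a unit vector orthogonal to $e_1$, then the reflection in $(e_1-\nu)/\sqrt2$ sends $e_1$ to
$\nu$. Hence $E\nu\subseteq U$.

The algebra $A$ is generated by $x_1,\dots,x_n$ and $\cos\theta_1,\dots,\cos\theta_j$. Each of these
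generators $\xi$ satisfies $1-\xi^2\in\Sq{n}+\omega\,\Sq{1}$, because
\begin{equation}
\label{eq:box}
1-x_l^2=\omega+\sum_{l'\ne l}x_{l'}^2,\qquad 1-\cos^2\theta_l=\Big(\frac{2x_l}{1+x_l^2}\Big)^2.
\end{equation}
So $\xi$ is the second coordinate of a unit vector orthogonal to $e_1$, and therefore
$\xi E\subseteq E$. It follows that $E=A$, and $Ae_1+\dots+Ae_k\subseteq U$. Finally, the unit vector
$\nu=e_{k+1}+\sum_lx_le_{l+1}$ is orthogonal to $e_1$. Thus $A\nu\subseteq U$, and so
$Ae_{k+1}\subseteq U$.
\end{proof}

In the next lemma, the $n$ squares needed to certify $|x_j|\le1$ are borrowed from coordinates that are
already in use, much as registers are reused in \cite{BC}. This is why each denominator costs only two
new squares.

\begin{lemma}
\label{lem:descend}
Let $1\le j\le n$, $M\ge2n+4$ and $\epsilon>0$. If $p\in A_{j-1}$ lies in
$\Sq{M}(A_j)+\omega\,\Sq{2}(A_j)$, then
$p+\epsilon^2\in\Sq{M+2}(A_{j-1})+\omega\,\Sq{2}(A_{j-1})$.
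\end{lemma}

\begin{proof}
Work over $A=A_{j-1}$, and let $\Lambda$ be the orthogonal sum of the two blocks $\Lambda(n+2)$ and
$\Lambda(M-n-2)$. Then $q(\Lambda)=\Sq{M}+\omega\,\Sq{2}$. Clearing denominators gives
$sp\in q(\Lambda)$, where $s=(1+x_j^2)^{2e}$ for some $e\ge1$.

By Hensel's lemma, the square root $x_j$ of $-1$ modulo $1+x_j^2$ lifts to a square root modulo $s^3$.
So $1+I^2=s^3P$ for some $I,P\in\R[x_j]$. Choose $\lambda>0$ small, and then $\kappa>0$ small, so that
\[
h:=2\lambda-\lambda^2s^2-\kappa^2P\in\R[x_j]
\]
is non-negative on $[-1,1]$. By \eqref{eq:lukacs} and \eqref{eq:box}, $h\in\Sq{n}+\omega\,\Sq{1}$. Thus
each block contains a vector $y$ with $q(y)=h$.

Let $a=\kappa^2s^2P$. By Lemma~\ref{lem:units}, $\Lambda$ is generated by unit vectors $\nu$ that lie in
a single block. For such a $\nu$, take $y$ in the other block and put
$\nu'=(1-\lambda s^2)\nu+sy$. Then $\nu'\in\nu+s\Lambda$ and
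\[
q(\nu')=(1-\lambda s^2)^2+s^2h=1-a.
\]
So Lemma~\ref{lem:remove} applies. Since $s$ is a square and $sa-\kappa^2=(\kappa I)^2$, identity
\eqref{eq:removed} shows that $p+\epsilon^2\in q(\Lambda)+\Sq{2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}\eqref{it:ball}]
Choose $\epsilon>0$ with $f-n\epsilon^2>0$ on $\Ball$. By Lemma~\ref{lem:start},
$f-n\epsilon^2\in\Sq{9n}(A_n)+\omega\,\Sq{2}(A_n)$. Since $9n\ge2n+4$, we can apply
Lemma~\ref{lem:descend} for $j=n,n-1,\dots,1$. This gives
$f\in\Sq{11n}(\R[x])+\omega\,\Sq{2}(\R[x])$.
\end{proof}

\section{A lower bound}
\label{sec:lower}

One quadratic polynomial shows that the linear order cannot be improved. The argument is that of Dai,
Lam and Peng \cite{DLP}.

\begin{proposition}
\label{prop:lower}
Let $m=0$ and $f=1+4\|x\|^2$. Every certificate for $f$ of the shape given in
Theorem~\ref{thm:main}\eqref{it:ks}, in Theorem~\ref{thm:main}\eqref{it:put}, or in
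Theorem~\ref{thm:unbounded} (with $\epsilon\le1$) contains at least $n$ squares in total. The same holds
for Theorem~\ref{thm:main}\eqref{it:schm} with the single constraint $1-\|x\|^2\ge0$. Moreover,
$n+1-\sum_k\cos\theta_k\notin\Sq{n-1}(\T_n)$.
\end{proposition}

\begin{proof}
Evaluate the certificate at $x=iv/\sqrt2$, where $v$ runs over the unit sphere of $\R^n$. There the
polynomials $f$, $1-\sum_kx_k^2$ and $\rho$ take the values $-1$, $3/2$ and $1/2$. If the certificate
contains the squares of $p_1,\dots,p_M$, then in each case $\sum_kc_kp_k(x)^2$ is a negative real number,
for certain constants $c_k>0$. So the numbers $p_k(x)$ are not all real. The map
$v\mapsto(\im p_k(iv/\sqrt2))_{k\le M}$ is thus continuous, odd and nowhere zero. The Borsuk--Ulam
theorem gives $M\ge n$.

For the last statement, argue in the same way at $\theta=iv$, where $v$ runs over the hypersurface
$\sum_k\cosh v_k=n+2$. Radial projection is an odd homeomorphism from this hypersurface onto the unit
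sphere.
\end{proof}

\section{Concluding remarks}
\label{sec:remarks}

The number of squares per multiplier in the standard certificates of non-negativity is of exact order
$n$ in the worst case, on bounded and on unbounded domains. In this respect the general certificates
behave like the $S$-Lemma. Linear bounds pass from these identities to rational functions as well,
because the non-zero sums of $2^k$ squares in a field form a group \cite{Lam}.

Three questions remain. First, we have not optimized the constants. Second, we prove no degree bounds,
and the moves in Lemma~\ref{lem:remove} can raise the degree considerably. The first level of an LMI
hierarchy with a solution of rank $O(n)$ may therefore lie far above the first feasible level, and it
would be useful to quantify this trade-off. Third, Theorem~\ref{thm:unbounded}\eqref{it:exact} keeps
$\rho$ as a weight. Expanding $\rho\sigma'$ gives $O(n^2)$ plain squares, and we do not know whether
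$O(n)$ plain squares suffice there.

\end{document}
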